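\documentclass[11pt]{amsart}
\usepackage[text={14.06cm,22.84cm},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Ob}{\overline{\Omega}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Partial regularity in Lipschitz domains]{Suitable weak solutions and partial regularity for the Navier-Stokes equations in Lipschitz domains}
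\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorem of Caffarelli, Kohn and Nirenberg to the no-slip boundary of an arbitrary uniformly Lipschitz domain of $\R^3$, bounded or not. For all data of finite energy we construct a global weak solution satisfying the local energy inequality up to the boundary. Every such solution satisfies the strong energy inequality. It also lies locally in a subcritical Serrin class $L^\infty_tL^q_x$, $q>3$, outside a closed set of zero one-dimensional parabolic Hausdorff measure. Where the boundary is $C^1$, it is H\"older continuous outside this set. The main tool is a splitting of the flow into a local and a nonlocal part, which requires no estimate of second derivatives.
\end{abstract}

\maketitle

\section{Introduction}

We study the behavior near a rough wall of weak solutions to the Navier-Stokes equations
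\begin{equation}\label{e.nse}
\left\{
\begin{aligned}
&\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\quad\nabla\cdot u=0&&\mbox{in }(0,\infty)\times\Omega,\\
&u=0&&\mbox{on }(0,\infty)\times\partial\Omega,
\end{aligned}
\right.
\end{equation}
where $\Omega\subset\R^3$ is a Lipschitz domain and the initial data $u_0$ has finite energy. Global weak solutions exist in any domain, by the works of Leray \cite{L34} and Hopf \cite{H51}. Building on ideas of Scheffer, Caffarelli, Kohn and Nirenberg \cite{CKN82} proved that, under a local energy inequality, the interior singular set has zero one-dimensional parabolic Hausdorff measure; see also \cite{Lin98}.

This theorem was carried to a flat no-slip boundary by Seregin \cite{Ser02}, and to $C^2$ boundaries by Seregin, Shilkin and Solonnikov \cite{SSS04}. Other approaches to $\ep$-regularity at smooth boundaries are given in \cite{ABP23,Li26}. To our knowledge, the roughest boundaries treated so far are those of Breit \cite{Br22}, who proves a partial regularity theorem for boundaries of class $W^{2-1/m,m}$, $m>\frac{15}4$. Such boundaries are still $C^{1,\alpha}$. The problem has remained open for $C^1$ domains, and for domains with edges and corners.

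\smallskip

An older question is tied to this one. In an unbounded domain it is not known in general whether some weak solution satisfies the \emph{strong} energy inequality, that is, the energy inequality issued from almost every time. This is the inequality on which Leray's structure theorem rests. It was obtained by Leray in $\R^3$, by Miyakawa and Sohr \cite{MS88} in smooth exterior domains, and by Farwig, Kozono and Sohr \cite{FKS05} in all uniformly $C^2$ domains.

\smallskip

In both questions the obstacle is the pressure. Since the work of Sohr and von Wahl \cite{SvW86}, it has been controlled through $L^m$ estimates for $\nabla^2u$ and $\nabla p$. Estimates of second derivatives fail in Lipschitz domains, already for the Laplacian \cite{JK95}. Our goal is to answer both questions for uniformly Lipschitz domains, with no restriction on the Lipschitz constant.

\subsection{Definition of suitable weak solutions}

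Throughout the paper $\Omega\subset\R^3$ is open, connected and \emph{uniformly Lipschitz}. This means that there are $r_0,M>0$ with the following property. For each $y\in\partial\Omega$ there are orthonormal coordinates centered at $y$ and an $M$-Lipschitz function $\psi:\R^2\to\R$ such that
\[
\Omega\cap B(y,r_0)=\{x_3>\psi(x')\}\cap B(y,r_0).
\]
Every bounded Lipschitz domain is of this type. We denote by $H$ and $V$ the closures of $C^\infty_{c,\sigma}(\Omega)$ in $L^2$ and $H^1$. Velocity fields are extended by zero outside $\Omega$. For $z=(t,x)$ we set
\[
\Omega_\rho(x):=\Omega\cap B(x,\rho),\qquad I_\rho(t):=(t-\rho^2,t+\rho^2),\qquad Q_\rho(z):=I_\rho(t)\times\Omega_\rho(x).
\]

\begin{definition}\label{def.sws}
A pair $(u,p)$ is a \emph{suitable weak solution} to \eqref{e.nse} with initial data $u_0\in H$ if the following conditions hold.

\noindent(i) We have $u\in L^\infty(0,\infty;H)\cap L^2_{loc}([0,\infty);V)$ and $p\in L^1_{loc}((0,\infty);L^2_{loc}(\Ob))$. The map $t\mapsto u(t)$ is weakly continuous in $H$, and $u(0)=u_0$.

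\noindent(ii) The equations \eqref{e.nse} hold in the sense of distributions.

\noindent(iii) For all nonnegative $\varphi\in C^\infty_c((0,\infty)\times\R^3)$,
\begin{equation}\label{e.lei}
2\int_0^\infty\!\!\int_\Omega|\nabla u|^2\varphi\leq\int_0^\infty\!\!\int_\Omega|u|^2(\partial_t\varphi+\Delta\varphi)+(|u|^2+2p)\,u\cdot\nabla\varphi .
\end{equation}

A point $z\in(0,\infty)\times\Ob$ is \emph{regular} if $u\in L^\infty_tL^m_x(Q_\rho(z))$ for some $\rho>0$ and some $m>3$. The remaining points form the \emph{singular set} $\Sigma$, which is closed in $(0,\infty)\times\Ob$.
\end{definition}

\begin{remark}\label{rem.def}
(1) The test functions in \eqref{e.lei} need not vanish on $\partial\Omega$. The assumption on $p$ in (i) is automatic, by Proposition \ref{prop.pressure}.

\noindent(2) Regularity is defined by Serrin's condition. At interior points and at $C^1$ boundary points it is equivalent to the usual notion, local boundedness, by Theorem \ref{theo.C1}. At other boundary points we do \emph{not} claim boundedness. Nor do we expect it from local hypotheses: potential flow is unbounded at a re-entrant edge, and a pressure that varies rapidly in time can excite such a flow from far away. This last observation is only a motivation and is not used below.
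\end{remark}

\subsection{Outline of our results}

Our first result concerns existence.

\begin{theorem}\label{theo.exist}
Every suitable weak solution satisfies the strong energy inequality
\begin{equation}\label{e.sei}
\|u(t_2)\|_{L^2(\Omega)}^2+2\int_{t_1}^{t_2}\|\nabla u\|_{L^2(\Omega)}^2\,dt\leq\|u(t_1)\|_{L^2(\Omega)}^2
\end{equation}
for almost all $t_1>0$ and all $t_2>t_1$. For any $u_0\in H$ there exists a suitable weak solution with initial data $u_0$, for which \eqref{e.sei} holds also with $t_1=0$.
\end{theorem}

The main result of the paper is the following. We write $\mathcal P^1$ for the one-dimensional parabolic Hausdorff measure.

\begin{theorem}\label{theo.ckn}
There exist $q>3$ and $\ep_*>0$, depending only on $\Omega$, such that the following holds for every suitable weak solution. If $z\in(0,\infty)\times\Ob$ and
\begin{equation}\label{e.crit}
\limsup_{\rho\to0}\frac1\rho\int_{Q_\rho(z)}|\nabla u|^2<\ep_*,
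\end{equation}
then $u\in L^\infty_tL^q_x(Q_\rho(z))$ for some $\rho>0$. Consequently
\[
\mathcal P^1(\Sigma)=0.
\]
Moreover, $\Sigma\cap([\delta,T]\times\Ob)$ is compact for all $0<\delta<T<\infty$.
\end{theorem}

\begin{theorem}\label{theo.C1}
Let $z=(t,x)$ be a regular point of a suitable weak solution. If $x\in\Omega$, or if $\partial\Omega$ is $C^1$ near $x$, then $u$ is H\"older continuous on $\overline{Q_\rho(z)}$ for some $\rho>0$.
\end{theorem}

In $C^1$ domains we thus obtain the theorem of Caffarelli, Kohn and Nirenberg in its classical form. The strong energy inequality in domains with no regularity at all remains open.

\smallskip

The starting point is the idea used by Maekawa, Miura and Prange \cite{MMP19} to construct local energy solutions in the half-space. They split the flow into two parts. The \emph{local} part solves the Stokes system forced by the localized nonlinearity, and is estimated by maximal regularity. The \emph{nonlocal} part carries the influence of distant regions through the pressure, and they estimate it by explicit kernels. No kernels are available here. Their role is taken by Proposition \ref{prop.nonloc} at small scales, and by the $L^2$ theory of the Stokes operator at large scales.

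Three further points make the argument work.

First, the linear theory in Lipschitz domains, due to Shen \cite{Sh12}, Kunstmann and Weis \cite{KW17} and Tolksdorf \cite{To18}, covers only exponents in an interval $(\frac32-\ep,3+\ep)$. Both ends are needed. The nonlinearity is better than integrable in time only for space exponents below $\frac32$, and subcriticality requires an exponent above $3$.

Second, we do not iterate a norm of the pressure, since its viscous part is singular at a rough wall. We iterate a norm of $\partial_tu$, and recover the pressure from the equation at each scale.

Third, the linear theory provides no H\"older estimate, and decay of the scaled energies gives only a Morrey bound. We therefore prove that this decay holds in $L^q$ average over the center of the cylinder (Proposition \ref{prop.decay}). This is what leads to Serrin's class.

\smallskip

Some other ingredients are borrowed. Improving the space integrability of a homogeneous Stokes flow at a fixed time exponent is the method of \cite{Ser02}. Combining local $L^m$ theory with global $L^2$ theory is the method of \cite{FKS05}. The treatment of the cubic term in Lemma \ref{lem.cacc} and the final covering argument come from \cite{CKN82}.

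\subsection{Notations}

Lemma \ref{lem.geom} provides constants $r_1>0$ and $K\geq4$, and for each $x\in\Ob$ two kinds of sets. The sets $U(x,\rho)$ are star-shaped and satisfy $\Omega_\rho(x)\subset U(x,\rho)\subset\Omega_{K\rho}(x)$. The \emph{comparison domain} $G$ at $x$ coincides with $\Omega$ in $B(x,r_1)$ and is similar to one fixed bounded Lipschitz domain $\Omega^*$.

We fix $q\in(3,\frac{10}3]$ such that Lemma \ref{lem.stokes} holds for $\Omega^*$, and we set
\[
\gamma:=1-\frac3q,\qquad s:=q'\in\Big[\frac{10}7,\frac32\Big),\qquad r:=\frac2{2-\gamma}>1,\qquad\kappa:=\frac1{4K^2}.
\]
Then $r'=\frac2\gamma$ and $\frac2r+\frac3s=4$. We write $\|\cdot\|_{a,b;Q}$ for the norm of $L^a_tL^b_x(Q)$, omitting $Q$ when it is clear, and $h_U$ for the mean of $h$ on $U$. The operators $\cS_G$ and $\cB_U$ solve the Stokes system and the divergence equation; see Appendix \ref{sec.app}. On a ball $B$ of radius comparable to $1$, the inequalities of H\"older and Gagliardo-Nirenberg give
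\begin{equation}\label{e.gn}
\big\||b|\,|\nabla u|\big\|_{L^s(B)}\leq C\|b\|_{L^2(B)}^\gamma\|b\|_{H^1(B)}^{1-\gamma}\|\nabla u\|_{L^2(B)}.
\end{equation}
A dilation of $\Omega$ changes $r_1$ but none of the constants in Appendix \ref{sec.app}. Hence estimates at a scale $\rho\leq r_1$ may be proved for $\rho=1$.

\subsection{Overview of the paper}

Section \ref{sec.pressure} contains the decomposition and the pressure estimates. Theorem \ref{theo.exist} is proved in Section \ref{sec.exist}. In Section \ref{sec.decay} we establish the decay of the scale-invariant quantities, from which Theorem \ref{theo.ckn} is deduced in Section \ref{sec.ckn}. Section \ref{sec.C1} treats $C^1$ boundaries. Appendix \ref{sec.app} collects the geometric facts and states the linear results that we quote.

\section{Pressure estimates}\label{sec.pressure}

Let $I$ be a bounded interval. We say that $v$ \emph{solves the Stokes system with force $F$} in $I\times\Omega_\rho(x)$ if $v\in L^r(I;H^1(B(x,\rho)))$ is divergence-free and vanishes outside $\Omega$, if $\partial_tv,F\in L^r_tL^s_x$, and if
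\[
\partial_tv-\Delta v+\nabla\pi=F\qquad\mbox{in }I\times\Omega_\rho(x)
\]
for some distribution $\pi$.

\subsection{Localization}

\begin{lemma}\label{lem.loc}
Let $s\leq m\leq n<\infty$ with $n\geq2$ and $\frac1m\leq\frac1n+\frac13$. Let $K\rho\leq r_1$ and $U:=U(x,\rho)$, and let $v$ solve the Stokes system with force $F$ in $I\times\Omega_{K\rho}(x)$.

\noindent{\rm(i)} For almost all $t\in I$,
\begin{equation}\label{e.pi}
\|\pi-\pi_U\|_{L^n(U)}\leq C\big(\|\nabla v\|_{L^n(U)}+\|\partial_tv\|_{L^m(U)}+\|F\|_{L^m(U)}\big).
\end{equation}

\noindent{\rm(ii)} Let $\varphi\in C^\infty_c(\R\times B(x,\rho))$, and set $\beta:=\cB_U(v\cdot\nabla\varphi)$ and $w:=\varphi v-\beta$. Then $w(t)\in H^1_0(U)$ is divergence-free, and
\[
\partial_tw-\Delta w+\nabla\big(\varphi(\pi-\pi_U)\big)=\varphi F+g
\]
holds both in $\Omega$ and in any domain that coincides with $\Omega$ in $B(x,K\rho)$. Here $g$ is supported in $\overline U$ and, with all norms taken on $I\times U$,
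\begin{equation}\label{e.g}
\|g\|_{r,n}+\|\partial_t\beta\|_{r,n}+\|\beta\|_{L^r_tW^{2,n}_x}\leq C\big(\|v\|_{L^r_tW^{1,n}_x}+\|\partial_tv\|_{r,m}+\|F\|_{r,m}\big).
\end{equation}
The constants depend only on $m$, $n$, $K$, $\rho$ and $\|\varphi\|_{C^2}$.
\end{lemma}

\begin{proof}
The condition on the exponents gives $L^m(U)\subset W^{-1,n}(U)$ and $W^{1,m}_0(U)\subset L^n(U)$. The first embedding and \eqref{e.necas} prove (i).

For (ii), note that $v\cdot\nabla\varphi=\nabla\cdot(\varphi v)$ lies in $W^{1,n}_0(U)$ and has mean zero. By \eqref{e.bog}, $\beta$ is bounded in $L^r_tW^{2,n}_0(U)$. Likewise $\partial_t\beta=\cB_U(\partial_t(v\cdot\nabla\varphi))$ is bounded in $L^r_tW^{1,m}_0(U)$. A direct computation gives
\[
g=(\partial_t\varphi-\Delta\varphi)v-2\nabla\varphi\cdot\nabla v+(\pi-\pi_U)\nabla\varphi-\partial_t\beta+\Delta\beta,
\]
and \eqref{e.g} follows from \eqref{e.pi}.
\end{proof}

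Suppose that $F=0$, and that $\varphi$ vanishes near the initial time of $I$. Then $w=\cS_Gg$ for the comparison domain $G$ at $x$, by the uniqueness statement in Section \ref{sec.appstokes}.

\subsection{The nonlocal part}

A flow with no force near a point gains integrability in space, although not in time.

\begin{proposition}\label{prop.nonloc}
Let $r_1\geq1$, and let $v$ solve the Stokes system with zero force in $Q_1=Q_1(z)$. Then
\[
\|v\|_{L^r_tW^{1,q}_x(Q_\kappa)}+\|\partial_tv\|_{r,q;Q_\kappa}\leq CN,\qquad N:=\|v\|_{L^r_tH^1_x(Q_1)}+\|\partial_tv\|_{r,s;Q_1}.
\]
In particular $\|v\|_{\infty,q;Q_\kappa}\leq CN$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Apply Lemma \ref{lem.loc} with $\rho=\frac1K$ and $(m,n)=(s,2)$. Take $\varphi$ compactly supported in $I_1$ in time and equal to $1$ on $Q_{1/(2K)}$. Then $w=\cS_Gg$ with $\|g\|_{r,2}\leq CN$. By \eqref{e.mr} and \eqref{e.smooth},
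\[
\|\partial_tw\|_{r,2}+\|w\|_{L^r_tW^{1,q}_x}\leq CN.
\]
The field $\beta$ obeys the same bounds, by \eqref{e.g} and $W^{2,2}_0(U)\subset W^{1,q}(U)$. Hence so does $v=w+\beta$ on $Q_{1/(2K)}$.

\smallskip

\noindent\emph{Step 2.} Apply Lemma \ref{lem.loc} on $I_{1/(2K)}$, with $\rho=\frac1{2K^2}$ and $(m,n)=(2,q)$. Take $\varphi$ compactly supported in this time interval and equal to $1$ on $Q_\kappa$. By Step 1, $\|g\|_{r,q}+\|\partial_t\beta\|_{r,q}\leq CN$. Then \eqref{e.mr} gives $\|\partial_tw\|_{r,q}\leq CN$, so $\|\partial_tv\|_{r,q;Q_\kappa}\leq CN$. The last assertion follows from the embedding $W^{1,r}\subset L^\infty$ in time.
\end{proof}

\subsection{The global estimate}\label{sec.global}

In this subsection and in Section \ref{sec.exist} we dilate $\Omega$ so that $r_1\geq3K$. Let $\{x_j\}$ be a maximal $1$-separated subset of $\Ob$, and let $U_j:=U(x_j,3)$. These sets cover $\Omega$ with bounded overlap. Let $\{\chi_j\}$ be a partition of unity on $\Ob$, with $\chi_j$ supported in $B(x_j,2)$ and bounded in $C^1$ uniformly in $j$.

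\begin{proposition}\label{prop.pressure}
Let $u,b\in L^\infty(0,T;H)\cap L^2(0,T;V)$ have norms at most $\Lambda$. Assume that $\partial_tu-\Delta u+b\cdot\nabla u$ vanishes on divergence-free test fields. Then it equals $-\nabla p$ for a function $p$ such that, for all $\delta\in(0,T)$,
\begin{equation}\label{e.global}
\int_\delta^T\Big(\sum_j\|\partial_tu\|_{L^s(U_j)}^2+\|p-p_{U_j}\|_{L^2(U_j)}^2\Big)^{\frac r2}dt\leq C(\Omega,\Lambda,\delta,T).
\end{equation}
\end{proposition}

\begin{proof}
Since $(2-\gamma)r=2$, inequality \eqref{e.gn} on the balls $B_j:=B(x_j,3K)$ gives
\begin{equation}\label{e.sumf}
\sum_j\int_0^T\|b\cdot\nabla u\|_{L^s(U_j)}^r\,dt\leq C\Lambda^{\gamma r}\sum_j\int_0^T\|b\|_{H^1(B_j)}^2+\|\nabla u\|_{L^2(B_j)}^2\,dt\leq C.
\end{equation}
Let $\eta(t)$ be smooth, vanishing near $t=0$ and equal to $1$ for $t\geq\delta$.

\smallskip

\noindent\emph{Step 1: local part.} Set $F_j:=-\eta\chi_j\,b\cdot\nabla u$ and $v_j:=\cS_{G_j}F_j$, where $G_j$ is the comparison domain at $x_j$. Apply Lemma \ref{lem.loc} to $v_j$ with $\rho=3$ and $(m,n)=(s,2)$, using a cut-off equal to $1$ on $[0,T]\times B(x_j,2)$. We obtain fields $w_j$ and $g_j$ supported in $\overline{U_j}$, such that $w_j$ solves the Stokes system in $\Omega$ with force $F_j+g_j$. By \eqref{e.mr}, \eqref{e.smooth} and \eqref{e.g},
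\[
\|w_j\|_{L^r_tH^1_x}+\|\partial_tw_j\|_{r,s}+\|g_j\|_{r,2}\leq C\|F_j\|_{r,s},
\]
with $C$ independent of $j$. Put $u_{loc}:=\sum_jw_j$ and $g:=\sum_jg_j$. We use the bounded overlap, the inclusion $\ell^r\subset\ell^2$ and \eqref{e.sumf}. They show that $u_{loc}$ is bounded in $L^r(0,T;V)$, that $g$ is bounded in $L^r(0,T;L^2(\Omega))$, and that $\partial_tu_{loc}$ satisfies the bound claimed for $\partial_tu$.

\smallskip

\noindent\emph{Step 2: nonlocal part.} The field $u_{nonloc}:=\eta u-u_{loc}$ lies in $L^r(0,T;V)$ and vanishes near $t=0$. It solves the Stokes system in $\Omega$ with force $\eta'u-g\in L^r(0,T;L^2(\Omega))$. By uniqueness, $u_{nonloc}=\cS_\Omega(\eta'u-g)$. Maximal regularity in $L^2$ holds in any domain (Section \ref{sec.appstokes}), so $\partial_tu_{nonloc}$ is bounded in $L^r(0,T;L^2(\Omega))$. This proves the estimate for $\partial_tu$.

\smallskip

\noindent\emph{Step 3: pressure.} The pressure exists by de Rham's theorem. Its estimate follows from \eqref{e.pi} with $(m,n)=(s,2)$, from \eqref{e.sumf} and from the bound for $\partial_tu$.
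\end{proof}

We normalize the pressure by $p_{U_1}=0$. As $\Omega$ is connected, each $U_j$ is joined to $U_1$ by a finite chain of overlapping sets $U_i$. Hence \eqref{e.global} also bounds $p$ in $L^r(\delta,T;L^2(\Omega\cap B))$ for every ball $B$.

\section{Existence of suitable weak solutions}\label{sec.exist}

\begin{proof}[Proof of Theorem \ref{theo.exist}]
\emph{Step 1: regularized problem.} Let $\bA$ be the Stokes operator in $H$ and $J_k:=(1+k^{-1}\bA^{1/2})^{-1}$. Since $\|\bA^{1/2}v\|_2=\|\nabla v\|_2$, the spectral theorem gives
\[
\|J_kv\|_2\leq\|v\|_2,\quad\|\nabla J_kv\|_2\leq\min(\|\nabla v\|_2,k\|v\|_2),\quad\|v-J_kv\|_2\leq k^{-1}\|\nabla v\|_2 .
\]
In any domain, the system
\[
\partial_tu_k-\Delta u_k+b_k\cdot\nabla u_k+\nabla p_k=0,\qquad b_k:=J_ku_k,\qquad u_k(0)=u_0,
\]
has a global weak solution in $L^\infty_tH\cap L^2_{loc}([0,\infty);V)$ which satisfies the energy equality \cite[Chapter V, Section 2]{So01}. Proposition \ref{prop.pressure} applies to it, uniformly in $k$.

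For fixed $k$ we have $b_k\in L^\infty_tL^6_x$, hence $b_k\cdot\nabla u_k\in L^2_t(L^{3/2}_x)_{loc}$. We mollify the equation in time and test it against $\varphi$ times the mollified velocity. Since $p_k\in L^r_tL^2_x$ and $u_k\in L^{r'}_tL^2_x\cap L^2_tL^3_x$ locally, the mollification can be removed. We find
\begin{equation}\label{e.leik}
2\iint|\nabla u_k|^2\varphi=\iint|u_k|^2(\partial_t\varphi+\Delta\varphi)+\big(|u_k|^2b_k+2p_ku_k\big)\cdot\nabla\varphi
\end{equation}
for all $\varphi\in C_c^\infty((0,\infty)\times\R^3)$.

\smallskip

\noindent\emph{Step 2: convergence.} By the standard compactness argument, a subsequence of $u_k$ converges to a weakly continuous weak solution $u$ with $u(0)=u_0$, which satisfies \eqref{e.sei} with $t_1=0$. The convergence is strong in $L^2((0,T)\times(\Omega\cap B))$ for all $T$ and all balls $B$, and $b_k$ has the same limit. Both sequences are bounded in $L^\infty_tL^2_x\cap L^{10/3}_{t,x}$. They therefore converge locally in $L^{r'}_tL^2_x$ and in $L^3_{t,x}$. Along a further subsequence, $p_k$ converges weakly in $L^r(\delta,T;L^2(\Omega\cap B))$ for all $\delta$, $T$ and $B$. Passing to the limit in \eqref{e.leik} gives \eqref{e.lei}.

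\smallskip

\noindent\emph{Step 3: no energy enters from infinity.} Let $(u,p)$ be any suitable weak solution. By Proposition \ref{prop.pressure} with $b=u$,
\[
P(t):=\Big(\sum_j\|p(t)-p_{U_j}(t)\|_{L^2(U_j)}^2\Big)^{\frac12}\in L^r_{loc}(0,\infty).
\]
For almost every $t$ we may thus define a continuous functional on $H^1_0(\Omega)$ by
\[
\ell(v):=\sum_j\int_{U_j}(p-p_{U_j})\,\nabla\cdot(\chi_jv).
\]
If $v$ has bounded support, then $\ell(v)=\int p\,\nabla\cdot v$. Hence $\ell$ vanishes on $C^\infty_{c,\sigma}(\Omega)$, and by density $\ell(u(t))=0$.

Let $0\le\phi\in C_c^\infty(\R^3)$ be equal to $1$ on the unit ball, and let $\phi_R:=\phi(\cdot/R)$ for $R\geq1$. Since $\nabla\cdot u=0$,
\[
\Big|\int_\Omega p\,u\cdot\nabla\phi_R\Big|=\big|\ell((\phi_R-1)u)\big|\leq CP(t)\,\|u(t)\|_{L^2(|x|>R)}.
\]
By dominated convergence, the right hand side tends to $0$ in $L^1_{loc}(0,\infty)$ as $R\to\infty$. Now take $\varphi=\eta(t)\phi_R(x)$ in \eqref{e.lei}, with $0\leq\eta\in C_c^\infty(0,\infty)$. The other terms containing derivatives of $\phi_R$ are $O(R^{-1})$, because $u\in L^2\cap L^3((0,T)\times\Omega)$. In the limit,
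\[
2\int\eta\,\|\nabla u\|_2^2\,dt\leq\int\eta'\,\|u\|_2^2\,dt .
\]
This gives \eqref{e.sei} for almost all $t_1<t_2$, and weak continuity extends it to all $t_2>t_1$.
\end{proof}

\section{Decay of the scale-invariant quantities}\label{sec.decay}

From now on $(u,p)$ is a suitable weak solution. We consider only cylinders $Q_\rho=Q_\rho(z)$ with $z=(t,x)$, $x\in\Ob$, $\rho\leq r_1$ and $\rho^2<t$. We set
\begin{gather*}
E(z,\rho):=\frac1\rho\int_{Q_\rho}|\nabla u|^2,\qquad X(z,\rho):=\Big(\frac1\rho\|u\|_{\infty,2;Q_\rho}^2+E(z,\rho)\Big)^{\frac12},\\
D(z,\rho):=\frac1\rho\|\partial_tu\|_{r,s;Q_\rho},\qquad Z(z,\rho):=\rho^{-\frac12-\gamma}\|u\|_{r',2;Q_\rho},
\end{gather*}
and
\[
\Phi:=X+D,\qquad W:=Z+D .
\]
These quantities are invariant under the Navier-Stokes scaling, and they are finite by Proposition \ref{prop.pressure}. We have $E\leq\Phi^2$, and
\begin{equation}\label{e.double}
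\Phi(z,\rho)\leq2\Phi(z',2\rho)\qquad\mbox{whenever }Q_\rho(z)\subset Q_{2\rho}(z').
\end{equation}
At scale $1$, inequality \eqref{e.gn} and H\"older's inequality in time give
\begin{equation}\label{e.f}
\big\||u|\,|\nabla u|\big\|_{r,s;Q_1}\leq CX(z,1)E(z,1)^{\frac12}.
\end{equation}

\begin{lemma}\label{lem.cacc}
Let $L:=2K$. If $E(z,L\rho)\leq1$, then
\[
X(z,\rho)\leq L^{-2}X(z,L\rho)+CW(z,L\rho).
\]
\end{lemma}

\begin{proof}
Let $\rho=1$ and $U:=U(x,2)\subset\Omega_L(x)$. Take $\varphi\geq0$ supported in $I_2(t)\times B(x,2)$ and equal to $1$ on $Q_1$. Since $\int u\cdot\nabla\varphi\,dx=0$, we may subtract from $h:=|u|^2+2p$ its mean over $U$ in \eqref{e.lei}. With the usual cut-off in time we obtain
\[
X(z,1)^2\leq C\|u\|_{2,2;Q_L}^2+C\|h-h_U\|_{r,2;I_2\times U}\|u\|_{r',2;Q_L}.
\]
By \eqref{e.pi} for $p$ and \eqref{e.necas} for $|u|^2$,
\[
\|h-h_U\|_{r,2;I_2\times U}\leq C\big(\|\nabla u\|_{r,2;Q_L}+\|\partial_tu\|_{r,s;Q_L}+\||u|\,|\nabla u|\|_{r,s;Q_L}\big).
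\]
By \eqref{e.f} and the hypothesis on $E$, this is at most $C(X+D)(z,L)$. Hence $X(z,1)^2\leq C\big(Z^2+(X+D)Z\big)(z,L)$, and Young's inequality concludes the proof.
\end{proof}

The next estimate is the core of the paper. It is linear in $\Phi$, and only the dissipation is required to be small.

\begin{proposition}\label{prop.decay}
There is a constant $C_0$ such that the following holds. If $z_0=(t_0,x_0)$, $0<\theta\leq\frac\kappa4$ and $E(z_0,\rho)\leq\theta^{4/(r-1)}$, then
\begin{align}
\Big(\rho^{-3}\int_{\Omega_{\kappa\rho/2}(x_0)}\Phi\big((t_0,x),\theta\rho\big)^q\,dx\Big)^{\frac1q}&\leq C_0\,\theta\,\Phi(z_0,\rho),\label{e.avg}\\
\Phi(z_0,\theta\rho)&\leq C_0\,\theta^\gamma\,\Phi(z_0,\rho).\label{e.point}
\end{align}
\end{proposition}

\begin{proof}
We rescale and translate so that $\rho=1$ and $z_0=(0,0)$. Write $\Phi_0:=\Phi(z_0,1)$ and $e:=E(z_0,1)^{1/2}$, so that $e^{r-1}\leq\theta^2$. We prove \eqref{e.avg} for all $\theta\leq\frac\kappa2$.

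\smallskip

\noindent\emph{Step 1: decomposition.} Let $G$ be the comparison domain at $x_0$. Starting from $t=-1$, define
\[
u_{loc}:=-\cS_G\big(\mathbf 1_{Q_1}u\cdot\nabla u\big),\qquad v:=u-u_{loc}\quad\mbox{in }Q_1 .
\]
By \eqref{e.mr}, \eqref{e.smooth} and \eqref{e.f},
\begin{equation}\label{e.uloc}
\|\partial_tu_{loc}\|_{r,s}+\|u_{loc}\|_{L^r_tH^1_x}\leq Ce\Phi_0 .
\end{equation}
The nonlocal part $v$ solves the Stokes system with zero force in $Q_1$. Proposition \ref{prop.nonloc} gives
\begin{equation}\label{e.v}
\|v\|_{W^{1,r}(I_\kappa;L^q(\Omega_\kappa))}\leq C\Phi_0 .
\end{equation}
In particular $\|u_{loc}\|_{\infty,2;Q_\kappa}\leq\|u\|_{\infty,2;Q_\kappa}+\|v\|_{\infty,2;Q_\kappa}\leq C\Phi_0$. We interpolate this with \eqref{e.uloc} in time. Since $r/r'=r-1$, we get
\begin{equation}\label{e.uloc2}
\|u_{loc}\|_{r',2;Q_\kappa}+\|\partial_tu_{loc}\|_{r,s}\leq Ce^{r-1}\Phi_0\leq C\theta^2\Phi_0 .
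\end{equation}

\noindent\emph{Step 2: estimate of $W$.} Let $x\in\Omega_{\kappa/2}$, $z:=(0,x)$ and $\theta\leq\sigma\leq\frac\kappa2$, so that $Q_\sigma(z)\subset Q_\kappa$. Put
\[
N_\sigma(x):=\|v\|_{W^{1,r}(I_\kappa;L^q(\Omega_\sigma(x)))}.
\]
Then $\|v\|_{\infty,q;Q_\sigma(z)}\leq CN_\sigma(x)$, with $C$ independent of $\sigma$. Recall that $\frac32-\frac3q=\frac12+\gamma$, $\frac2{r'}=\gamma$ and $\frac3s-\frac3q=1+2\gamma$. H\"older's inequality therefore gives
\[
\sigma^{-\frac12-\gamma}\|v\|_{r',2;Q_\sigma(z)}\leq C\sigma^\gamma N_\sigma(x),\qquad\sigma^{-1}\|\partial_tv\|_{r,s;Q_\sigma(z)}\leq C\sigma^{2\gamma}N_\sigma(x).
\]
Together with \eqref{e.uloc2}, this shows that
\[
W(z,\sigma)\leq C\sigma^\gamma N_\sigma(x)+C\sigma^{-1}\theta^2\Phi_0 .
\]
Since $q\geq r$, Minkowski's inequality, Fubini's theorem and \eqref{e.v} give $\|N_\sigma\|_{L^q(\Omega_{\kappa/2})}\leq C\sigma^{3/q}\Phi_0$. As $\gamma+\frac3q=1$ and $\sigma\geq\theta$, we conclude that
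\begin{equation}\label{e.W}
\big\|W((0,\cdot),\sigma)\big\|_{L^q(\Omega_{\kappa/2})}\leq C\sigma\Phi_0,\qquad\theta\leq\sigma\leq\tfrac\kappa2 .
\end{equation}

\noindent\emph{Step 3: estimate of $X$.} Let $n\geq0$ be the integer with $\frac\kappa{2L}<L^n\theta\leq\frac\kappa2$. For $i\leq n$ we have $E(z,L^i\theta)\leq e^2/\theta\leq1$. We may thus apply Lemma \ref{lem.cacc} $n$ times, which yields
\[
X(z,\theta)\leq L^{-2n}X(z,L^n\theta)+C\sum_{i=1}^nL^{-2i}W(z,L^i\theta).
\]
The first term on the right is at most $C\theta^2\Phi_0$. By \eqref{e.W}, the $L^q(\Omega_{\kappa/2})$ norm of the sum is at most $C\sum_iL^{-i}\theta\Phi_0$. Since $D\leq W$, this proves \eqref{e.avg}.

\smallskip

\noindent\emph{Step 4: pointwise estimate.} Let $\theta\leq\frac\kappa4$. By \eqref{e.double}, $\Phi(z_0,\theta)\leq2\Phi((0,x),2\theta)$ for all $x\in\Omega_\theta(x_0)$. This set has measure at least $c\theta^3$. So \eqref{e.avg}, with $2\theta$ in place of $\theta$, gives $\Phi(z_0,\theta)\leq C\theta^{1-3/q}\Phi_0$, which is \eqref{e.point}.
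\end{proof}

\section{Partial regularity}\label{sec.ckn}

We first prove a regularity criterion at one scale.

\begin{proposition}\label{prop.epreg}
There exists $\ep_0>0$ such that $\Phi(z_0,2\rho)\leq\ep_0$ implies
\[
\|u\|_{\infty,q;Q_{\kappa\rho/4}(z_0)}\leq C\rho^{-\gamma}.
\]
\end{proposition}

\begin{proof}
Let $\rho=1$ and $z_0=(0,0)$. We shall fix a small $\theta\leq\frac\kappa4$ in Steps 1 and 2, depending only on $\Omega$. We then set
\begin{equation}\label{e.eps}
\ep_*:=\theta^{4/(r-1)},\qquad\ep_0:=\tfrac12\ep_*^{1/2},\qquad\rho_k:=\theta^k .
\end{equation}

\noindent\emph{Step 1: pointwise decay.} We require $C_0\theta^{\gamma/4}\leq1$. Let $z=(t,x)$ with $|t|\leq1$ and $x\in\Omega_1$. By \eqref{e.double}, $\Phi(z,1)\leq2\ep_0$. Induction based on \eqref{e.point} gives, for all $k\geq0$,
\begin{equation}\label{e.morrey}
\Phi(z,\rho_k)\leq2\ep_0\,\rho_k^{3\gamma/4},\qquad E(z,\rho_k)\leq\ep_* .
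\end{equation}

\noindent\emph{Step 2: averaged decay.} Fix $|t|\leq1$. Let $R_k:=\frac12(1+\rho_k)$ and
\[
\Psi_k:=\big\|\Phi((t,\cdot),\rho_k)\big\|_{L^q(\Omega_{R_k})}.
\]
By \eqref{e.morrey}, estimate \eqref{e.avg} holds at scale $\rho_k$ around $(t,y)$ for every $y\in\Omega_{R_k}$. We raise it to the power $q$ and integrate in $y$. For $x\in\Omega_{R_{k+1}}$, the set $\Omega_{\kappa\rho_k/2}(x)$ is contained in $\Omega_{R_k}$ and has measure at least $c\rho_k^3$. Fubini's theorem thus gives $\Psi_{k+1}\leq C_1\theta\Psi_k$, with $C_1$ independent of $\theta$.

We require also $C_1\theta^{\gamma/4}\leq1$. Then $\Psi_k\leq C\rho_k^{1-\gamma/4}$. Since $q-3=q\gamma$, this reads
\begin{equation}\label{e.psi}
\rho_k^{-3}\Psi_k^q\leq C\rho_k^{3q\gamma/4}.
\end{equation}

The Gagliardo-Nirenberg inequality gives $\int_{Q_\sigma(z)}|u|^{10/3}\leq C\sigma^{5/3}X(z,\sigma)^{10/3}$. We integrate this over the centers. Using $q\leq\frac{10}3$, \eqref{e.morrey} and \eqref{e.psi}, we find
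\[
\int_{I_{\rho_k}(t)}\int_{\Omega_{1/2}}|u|^{\frac{10}3}\leq C\rho_k^{\frac53-3}\int_{\Omega_{R_k}}\Phi((t,x),\rho_k)^{\frac{10}3}dx\leq C\rho_k^{\frac53+\frac{10}3\cdot\frac{3\gamma}4}.
\]
In other words,
\begin{equation}\label{e.slab}
\|u\otimes u\|_{L^{5/3}(I_{\rho_k}(t)\times\Omega_{1/2})}\leq C\rho_k^{1+\frac{3\gamma}2},\qquad|t|\leq1,\ k\geq0 .
\end{equation}
The point is that the spatial domain in \eqref{e.slab} does not shrink with $k$.

\smallskip

\noindent\emph{Step 3: conclusion.} Let $\chi\in C^\infty_c(B(0,\frac12))$ be equal to $1$ on $B(0,\frac14)$. Starting from $t=-1$, define
\[
u_{loc}:=-\cS_G\nabla\cdot(\chi\,u\otimes u).
\]
The force is bounded in $L^r_tL^s_x$, by \eqref{e.f} and \eqref{e.slab}. As in the proof of Proposition \ref{prop.decay}, Proposition \ref{prop.nonloc} applies to $u-u_{loc}$, now in $Q_{1/4}$. Hence $u-u_{loc}$ is bounded in $L^\infty_tL^q_x(Q_{\kappa/4})$.

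For the local part we use \eqref{e.div} with $(m,n)=(\frac53,q)$. For $|t|\leq1$,
\[
\|u_{loc}(t)\|_{L^q(G)}\leq C\int_{-1}^t(t-\tau)^{-\frac9{10}-\frac\gamma2}\|\chi\,u\otimes u(\tau)\|_{L^{5/3}}\,d\tau .
\]
The range $t-\tau\geq1$ contributes a bounded amount. By H\"older's inequality and \eqref{e.slab}, the range $\rho_{k+1}^2\leq t-\tau<\rho_k^2$ contributes at most
\[
C\rho_k^{-\frac95-\gamma}\,\rho_k^{\frac45}\,\rho_k^{1+\frac{3\gamma}2}=C\rho_k^{\gamma/2}.
\]
The sum over $k$ converges, and the proposition is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo.ckn}]
Let $\theta$ and $\ep_*$ be as in \eqref{e.eps}, and assume \eqref{e.crit}. Then $E(z,\sigma)\leq\ep_*$ for all $\sigma$ up to some $\rho>0$. By \eqref{e.point},
\[
\Phi(z,\theta^k\rho)\leq\theta^{3\gamma k/4}\Phi(z,\rho)\longrightarrow0 .
\]
Proposition \ref{prop.epreg} applies for large $k$ and proves the first assertion.

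Consequently $\limsup_{\rho\to0}E(z,\rho)\geq\ep_*$ at every $z\in\Sigma$. We now argue as in \cite{CKN82}. Let $\Sigma'\subset\Sigma$ be compact, let $O\subset\R^4$ be an open neighborhood of $\Sigma'$, and let $\delta>0$. Vitali's lemma provides disjoint full cylinders $I_{\rho_i}(t_i)\times B(x_i,\rho_i)\subset O$, with $\rho_i<\delta$ and $E(z_i,\rho_i)>\ep_*/2$, whose fivefold dilates cover $\Sigma'$. Thus
\[
\sum_i\rho_i\leq\frac2{\ep_*}\int_O|\nabla u|^2 .
\]
Letting $\delta\to0$ shows that $\mathcal P^1(\Sigma')\leq C\int_O|\nabla u|^2$. In particular $\Sigma'$ has Lebesgue measure zero, so the integral can be made arbitrarily small. Hence $\mathcal P^1(\Sigma)=0$.

Finally, let $\rho:=\min(r_1,\sqrt\delta/2)$ and $z=(t,x)\in[\delta,T]\times\Ob$. By Proposition \ref{prop.pressure}, $\Phi(z,\rho)\leq\Lambda$ for a constant $\Lambda$ independent of $z$. Choose $\theta_1\leq\frac\kappa4$ with $C_0\theta_1^\gamma\Lambda\leq\ep_0$. As $|x|\to\infty$, $E(z,\rho)$ tends to $0$ uniformly in $t$. So for large $|x|$, \eqref{e.point} gives $\Phi(z,\theta_1\rho)\leq\ep_0$, and $z$ is regular. The closed set $\Sigma\cap([\delta,T]\times\Ob)$ is therefore bounded.
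\end{proof}

\section{Application to $C^1$ boundaries}\label{sec.C1}

\begin{proof}[Proof of Theorem \ref{theo.C1}]
Let $G$ be a bounded $C^1$ domain that coincides with $\Omega$ near $x$. If $x\in\Omega$, we take a ball. Section \ref{sec.pressure} remains valid when $q$ is decreased towards $3$. We may therefore assume that Lemma \ref{lem.stokes} holds in $G$ too. In addition, Lemma \ref{lem.C1} holds in $G$. All cut-offs below are supported close to $z$, and ``near $z$'' refers to a cylinder that shrinks finitely many times.

\smallskip

\noindent\emph{Step 1: nonlocal part.} Let $v$ solve the Stokes system with zero force near $z$. We claim that $v\in L^\infty_tC^\alpha_x$ near $z$ for some $\alpha>0$.

By Proposition \ref{prop.nonloc}, $v\in L^r_tW^{1,q}_x$ and $\partial_tv\in L^r_tL^q_x$ near $z$. Lemma \ref{lem.loc} with $(m,n)=(q,q)$ gives $w=\cS_Gg$ with $g\in L^r_tL^q_x$, and $\beta\in L^r_tW^{2,q}_x$. Since $\frac12+\frac3{2q}<1$, \eqref{e.lplq} and Young's inequality show that $w\in L^r_tW^{1,n}_x$ for all $n<\infty$. The same holds for $\beta$, and hence for $v$ near $z$.

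Choose $n>q$ and $\alpha>0$ with $\alpha+\frac3n<\gamma$. Lemma \ref{lem.loc} with exponents $(q,n)$ now gives $g\in L^r_tL^n_x$. The function $\tau^{-\frac\alpha2-\frac3{2n}}$ belongs to $L^{r'}(0,1)$, so \eqref{e.holder} yields $w\in L^\infty_tC^\alpha_x$. Moreover $\beta\in L^\infty_tW^{1,q}_x\subset L^\infty_tC^\gamma_x$, because $v\in L^\infty_tL^q_x$. The claim follows.

\smallskip

\noindent\emph{Step 2: local part.} Suppose that $u\in L^\infty_tL^m_x$ near $z$, with $3<m\leq\infty$. Let $u_{loc}:=-\cS_G\nabla\cdot(\chi\,u\otimes u)$, where $\chi$ is a cut-off equal to $1$ near $z$. Step 1 applies to $u-u_{loc}$. By \eqref{e.div}, $u_{loc}\in L^\infty_tL^{m_1}_x$ whenever $m_1\geq m$ and $\frac2m-\frac1{m_1}<\frac13$.

If $\frac1m=\frac13-\delta$, we may take $\frac1{m_1}=\max(0,\frac13-\frac32\delta)$. After finitely many steps, $u$ is bounded near $z$. We then use \eqref{e.div} on the first half of each time interval and \eqref{e.holder} on the second, with $n$ large and $\alpha$ small. This gives $u_{loc}\in L^\infty_tC^\alpha_x$, hence $u\in L^\infty_tC^\alpha_x$ near $z$.

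Finally, $\partial_tu\in L^r_tL^s_x$ implies $u\in C^{1/r'}_tL^s_x$ near $z$. Averaging over balls of radius $\sigma$, we get
\[
|u(t_1,y)-u(t_2,y)|\leq C\sigma^\alpha+C\sigma^{-3/s}|t_1-t_2|^{1/r'}.
\]
Optimizing in $\sigma$ proves the H\"older continuity in time.
\end{proof}

\appendix

\section{Auxiliary tools}\label{sec.app}

\subsection{Local geometry}

\begin{lemma}\label{lem.geom}
Let $r_1:=r_0/4$ and $K:=3M+4$.

\noindent{\rm(i)} For $x\in\Ob$ and $K\rho\leq r_1$ there is an open set $U(x,\rho)$, star-shaped with respect to a ball of radius $\rho/2$, such that $\Omega_\rho(x)\subset U(x,\rho)\subset\Omega_{K\rho}(x)$. In particular $|\Omega_\rho(x)|\geq c\rho^3$ for $\rho\leq r_1$.

\noindent{\rm(ii)} There is a bounded Lipschitz domain $\Omega^*$ with the following property. For each $x\in\Ob$, some image $G$ of $\Omega^*$ under a similarity satisfies $G\cap B(x,r_1)=\Omega_{r_1}(x)$.
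\end{lemma}

\begin{proof}
(i) If $\dist(x,\partial\Omega)\geq\rho$, take $U=B(x,\rho)$. Otherwise use the coordinates attached to a nearest boundary point, and set
\[
U:=\{\xi\in\Omega:\ |\xi'-x'|<\rho,\ |\xi_3-x_3|<(3M+3)\rho\}.
\]
Let $\xi\in U$, and let $\zeta$ lie in the ball of radius $\rho/2$ centered at $x+(3M+2)\rho e_3$. If $\zeta_3-\xi_3\geq2M\rho$, then $\zeta_3-\xi_3\geq M|\zeta'-\xi'|$, and the segment $[\xi,\zeta]$ stays above the graph. If not, the whole segment lies above the height $x_3+M\rho$, and hence again above the graph.

(ii) If $\dist(x,\partial\Omega)>r_1$, we map any ball contained in $\Omega^*$ onto $B(x,r_1)$. For the other points, let $\{y_j\}$ be dense in $\partial\Omega$, with graph functions $\psi_j$. Then $B(x,r_1)\subset B(y_j,r_0)$ for some $j$. Replace $\psi_j$ by $\psi_j(x')\min(1,(2-|x'|/r_0)_+)$. This function is $3M$-Lipschitz and is unchanged on $\{|x'|\leq r_0\}$. Choose disjoint discs with centers $c_j$ and radii $2^{1-j}r_0$ in a bounded subset of $\R^2$, and put
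\[
\psi^*(x'):=\sum_j2^{-j}\psi_j\big(2^j(x'-c_j)\big).
\]
Then $\psi^*$ is $3M$-Lipschitz with compact support. For large $R$, the domain $\Omega^*:=\{|x'|<R,\ \psi^*(x')<x_3<R\}$ is Lipschitz. Near $(c_j,0)$ it coincides with a rescaled copy of $\Omega\cap B(y_j,r_0)$.
\end{proof}

The purpose of (ii) is that the linear theory is needed in one fixed domain only. No dependence of its constants on the Lipschitz character has to be tracked.

\subsection{The divergence equation}

Let $U=U(x,\rho)$. Bogovskii's operator $\cB_U$ \cite[Section III.3]{Ga11} is linear. For $1<m<\infty$ and $k=0,1$, it maps the functions $h\in W^{k,m}_0(U)$ of mean zero into $W^{k+1,m}_0(U)^3$, with
\begin{equation}\label{e.bog}
\nabla\cdot\cB_Uh=h,\qquad\|\nabla^{k+1}\cB_Uh\|_{L^m(U)}\leq C(m,K)\|\nabla^kh\|_{L^m(U)} .
\end{equation}
By duality we have Ne\v cas's inequality
\begin{equation}\label{e.necas}
\|h-h_U\|_{L^m(U)}\leq C(m,K)\|\nabla h\|_{W^{-1,m}(U)} .
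\end{equation}
Since $U$ is star-shaped with respect to a ball, the divergence-free fields in $H^1_0(U)$ are limits in $H^1$ of fields in $C^\infty_{c,\sigma}(U)$.

\subsection{The Stokes system}\label{sec.appstokes}

In any domain $G$, let $\PP$ be the Helmholtz projection, and let $\bA$ be the Stokes operator, which is self-adjoint and nonnegative in $H(G)$. Starting from a given initial time $t_*$, we set
\[
\cS_GF(t):=\int_{t_*}^te^{-(t-\tau)\bA}\PP F(\tau)\,d\tau .
\]
For $1<a<\infty$ we have $\|\partial_t\cS_GF\|_{a,2}\leq C(a)\|F\|_{a,2}$, by de Simon's theorem \cite{dS64}. Weak solutions of the Stokes system with given force and zero initial data are unique in $L^1_tV(G)$. Indeed, the spectral projections of the difference of two solutions solve a linear differential equation with a bounded generator and zero data.

The following result is quoted from the literature. The boundedness of $\PP$ is due to Fabes, Mendez and Mitrea \cite{FMM98}, and the analyticity of the semigroup to Shen \cite{Sh12}. Estimate \eqref{e.mr} is due to Kunstmann and Weis \cite{KW17}, and \eqref{e.lplq} to Tolksdorf \cite{To18}.

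\begin{lemma}\label{lem.stokes}
Let $G\subset\R^3$ be a bounded Lipschitz domain, and let $q>3$ be sufficiently close to $3$. Let $q'\leq m\leq n\leq q$ and $1<a<\infty$. Then $\PP$ is bounded on $L^m(G)$, and $e^{-t\bA}$ is a bounded analytic semigroup on $L^m_\sigma(G)$. Moreover,
\begin{equation}\label{e.mr}
\|\partial_t\cS_GF\|_{a,m}\leq C\|F\|_{a,m}\qquad\mbox{on }(t_*,\infty)\times G,
\end{equation}
and for all $t>0$,
\begin{equation}\label{e.lplq}
\|e^{-t\bA}\PP F\|_{L^n}+t^{\frac12}\|\nabla e^{-t\bA}\PP F\|_{L^n}\leq Ct^{-\frac32(\frac1m-\frac1n)}\|F\|_{L^m}.
\end{equation}
\end{lemma}

The range of exponents is symmetric under duality, so \eqref{e.lplq} implies
\begin{equation}\label{e.div}
\|e^{-t\bA}\PP\nabla\cdot F\|_{L^n}\leq Ct^{-\frac12-\frac32(\frac1m-\frac1n)}\|F\|_{L^m}.
\end{equation}
Estimates \eqref{e.mr}--\eqref{e.div} are invariant under parabolic scaling. They therefore hold with the same constants in all domains similar to $G$.

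For $(m,n)=(s,2)$ and for $(m,n)=(2,q)$ we have $\frac12+\frac32(\frac1m-\frac1n)\leq\frac45$. Young's inequality then gives, on time intervals of length $T$,
\begin{equation}\label{e.smooth}
\|\cS_GF\|_{L^r_tH^1_x}\leq C_T\|F\|_{r,s},\qquad\|\cS_GF\|_{L^r_tW^{1,q}_x}\leq C_T\|F\|_{r,2}.
\end{equation}

In a bounded $C^1$ domain, $\PP$ is bounded on $L^m$ for all $1<m<\infty$ \cite{FMM98}. For these exponents, Geng and Shen \cite{GS25} proved the resolvent estimate
\[
|\lambda|\,\|v\|_{L^m}+|\lambda|^{\frac12}\|\nabla v\|_{L^m}\leq C\|F\|_{L^m},\qquad v=(\lambda+\bA)^{-1}\PP F,
\]
in every sector $|\arg\lambda|<\pi-\delta$. This gives \eqref{e.lplq} with $m=n$. The Gagliardo-Nirenberg inequalities, the semigroup property and duality then yield the following.

\begin{lemma}\label{lem.C1}
Let $G$ be a bounded $C^1$ domain. Then \eqref{e.lplq} holds for $1<m\leq n<\infty$, and \eqref{e.div} holds for $1<m\leq n\leq\infty$ with $m<\infty$. For $3<n<\infty$, $0<\alpha<1-\frac3n$ and $0<t\leq1$,
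\begin{equation}\label{e.holder}
\|e^{-t\bA}\PP F\|_{C^\alpha(\overline G)}\leq Ct^{-\frac\alpha2-\frac3{2n}}\|F\|_{L^n}.
\end{equation}
\end{lemma}

\end{document}
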